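\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\Om}{\Omega}
\newcommand{\ar}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\be}{\beta}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\hd}{\mbox{H-dim}\;}
\newcommand{\st}[2]{\medskip\noindent{\bf #1.} {\em #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{Brennan's Conjecture for the $p$ Laplacian and the\\ Dimension of $p$ Harmonic Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Fix $1<p<\infty$ and a bounded simply connected plane domain $\Om$. We prove that a positive $p$ harmonic function which vanishes on $\ar\Om$ has its gradient in weak $L^{2p}$ near $\ar\Om$. A slit disc shows that the exponent $2p$ is best possible for every $p$. This is the nonlinear form of Brennan's conjecture, including the endpoint. It is one of a family of inequalities which bound the multifractal spectrum of $p$ harmonic measure in all simply connected domains. In particular, the dimension of $p$ harmonic measure always lies between $1$ and $4/(p+2)$.
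\end{abstract}

\section{Introduction}

Let $\Om\subset\mathbb C$ be a bounded simply connected domain, with Green function $g$ and harmonic measure $\omega$. Makarov [Mak85] proved that $\omega$ has dimension one. The finer question is how many small discs can carry a prescribed amount of harmonic measure or, what is nearly the same, how large $|\nabla g|$ can be. Brennan [Br78] conjectured that $|\nabla g|^q$ is integrable near $\ar\Om$ for all $q<4$. Carleson and Makarov [CM94] related this to the number of discs of nearly maximal harmonic measure, and partial ranges of $q$ were obtained in a long series of papers, see [HS05]. Work of Carleson and Jones [CJ92] and Kraetzer [Kr96] led to the prediction that at most about $r^{-(2-1/\al)}$ disjoint discs of radius $r$ can have harmonic measure $r^\al$, see [Mak98]. Brennan's conjecture was proved in 2026 in [O26].

This paper treats the same questions for the $p$ Laplacian, where no conformal map is available. Write $B(z,r)$ for an open disc, $|F|$ for the area of a set $F$, and $d(z)$ for the distance from $z$ to $\ar\Om$. Fix $1<p<\infty$ and a neighborhood $N$ of $\ar\Om$. Let $\hat u>0$ be $p$ harmonic in $\Om\cap N$, that is, a weak solution of
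\[
\nabla\cdot(|\nabla\hat u|^{p-2}\nabla\hat u)=0, \tag{1.1}
\]
and suppose that $\hat u$ vanishes on $\ar\Om$ in the Sobolev sense. Set $\hat u=0$ outside $\Om$. The $p$ harmonic measure of $\hat u$ is the finite positive measure $\hat\mu$ on $\ar\Om$ determined by
\[
\int|\nabla\hat u|^{p-2}\lan\nabla\hat u,\nabla\phi\ran\,dA=-\int\phi\,d\hat\mu,\qquad \phi\in C_0^\infty(N). \tag{1.2}
\]
We denote by $\hd\hat\mu$ the infimum of the Hausdorff dimensions of Borel sets of full measure. The basic example is the capacitary function $u$ of the ring
\[
D=\Om\setminus\bar B(z_0,d(z_0)/2),\qquad z_0\in\Om .
\]
It is $p$ harmonic in $D$, equal to $0$ on $\ar\Om$, and equal to $1$ on the inner circle.

The study of $\hd\hat\mu$ was begun by Bennewitz and Lewis [BL05] for quasicircles. Lewis, Nystr\"om and Poggi-Corradini [LNP11] proved the next two theorems.

\st{Theorem A}{If $p\ge2$ then $\hd\hat\mu\le1$, and if $p\le2$ then $\hd\hat\mu\ge1$.}

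\st{Theorem B}{There is $c=c(p)$ such that $c^{-1}u/d\le|\nabla u|\le c\,u/d$ in $D$.}

Theorem A was refined in [L15], and its first half was extended to space in [ALV15]. When $p\ne2$ its inequalities are strict for the von Koch snowflake [BL05]. How far the dimension can move away from $1$ is one of the open problems listed in [L12]. As for the gradient, the general theory gives $\nabla u\in L^{p+\delta}$ for some small $\delta>0$ [KK94]. Our first theorem finds the exact exponent.

\st{Theorem 1}{Let $1<p<\infty$. There is a constant $c$, depending only on $p$, such that
\[
|\{z\in D:|\nabla u(z)|>\la\}|\le c\,d(z_0)^{2-2p}\,\la^{-2p}\qquad\mbox{for all }\la>0 .
\]
For every $\hat u$ as in (1.1), $\nabla\hat u$ is in weak $L^{2p}$ near $\ar\Om$, and so in $L^q$ near $\ar\Om$ for all $q<2p$. If $\Om$ is a disc slit along a radius, then $\nabla u\notin L^{2p}(D)$.}

The second theorem counts discs. Call a number $\be$ {\em admissible} if
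\[
1\le\be<\min(p,2)\qquad\mbox{or}\qquad\be>\max(p,2),
\]
and for such $\be$ put
\[
\ka=\frac{\be+p-2}{p-1},\qquad m=\frac{2p}{\ka\be},\qquad s=\frac m{p-1}=\frac{2p}{\be(\be+p-2)}. \tag{1.3}
\]

\st{Theorem 2}{Let $\hat u,\hat\mu$ be as in (1.1), (1.2), and let $\be$ be admissible. There are $C,r_0>0$ with the following property. Suppose that $0<r<r_0$, $t>0$, and that $w_1,\dots,w_n\in\ar\Om$ are at mutual distances at least $r/2$ and satisfy $\hat\mu(B(w_j,r))\ge t$. Then
\[
n\le C\,r^{-2}\,(r^\be/t)^{s}.
\]}

\st{Corollary 1}{For $\hat\mu$ almost every $w$,
\[
\min\Big(1,\frac4{p+2}\Big)\le\liminf_{r\to0}\frac{\log\hat\mu(B(w,r))}{\log r}\le\limsup_{r\to0}\frac{\log\hat\mu(B(w,r))}{\log r}\le\max\Big(1,\frac4{p+2}\Big).
\]
In particular,
\[
\frac4{p+2}\le\hd\hat\mu\le1\quad\mbox{if }p\ge2,\qquad\quad 1\le\hd\hat\mu\le\frac4{p+2}\quad\mbox{if }1<p\le2 .
\]}

\st{Corollary 2}{Let $\al\ge1/p$ lie outside the closed interval with endpoints $4/(p+2)$ and $p^2/(3p-2)$. If $t=r^\al$ in Theorem 2, then $n\le Cr^{-f_p(\al)}$, where
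\[
f_p(\al)=2-\frac{2p}{\big(\sqrt\al+\sqrt{\al+p-2}\,\big)^2}.
\]}

Corollary 1 contains Theorem A and adds an explicit bound on the other side. For instance, $\hd\hat\mu<4/3$ for every $p$. We do not claim that $4/(p+2)$ is the extremal dimension, so the problem in [L12] is bounded here but not solved exactly. The proofs also cover $p=2$, where $f_2(\al)=2-1/\al$ is the predicted bound mentioned above. We make no claim of priority in that case.

All of these statements follow from one inequality.

\st{Theorem 3}{Let $d(z_0)=2$ and let $\be$ be admissible. There is $c=c(p,\be)$ such that
\[
|\{z\in D:u(z)>\la\,d(z)^\ka\}|\le c\,|\Om|\,\la^{-m}\qquad\mbox{for all }\la>0 .
\]
If $\be=1$, so that $\ka=1$ and $m=2p$, the factor $|\Om|$ can be omitted.}

The proof compares $u$ with the functions $\la|z-\xi|^\ka$. They are $p$ subharmonic, so the set where $u$ exceeds one of them has no holes. This gives a sign to a count of the critical points of $u/|z-\xi|^\ka$, and integration in $\xi$ gives a sign to the integral of a Jacobian. The idea of weighing maxima against saddles of such a quotient and then integrating over $\xi$ is not ours. It comes from the proof of Brennan's conjecture in [O26], which we cite from memory; no result of that paper is used. Averages of the curvature of level sets have also been used for harmonic measure in space by Badger and Jain [BJ26].

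Our contribution is to show that, for every $p$, two integrations by parts turn the Jacobian inequality into an exact first order differential inequality. This monotonicity formula needs neither a conformal map nor a compactness argument, and it loses nothing in the exponent.

Section 2 collects the estimates we need. In section 3 we deduce Theorems 1 and 2 and the corollaries from Theorem 3. Sections 4 and 5 contain the proof of Theorem 3.

\section{Basic Estimates.}

Constants $c\ge1$ depend only on $p$ and, when it is present, on $\be$. Constants $C$ may depend also on $\Om,N,z_0$ and $\hat u$. Both may change from line to line. Results of [LNP11] are numbered as in the arXiv version, where Theorem B is Theorem 2. After a translation and a dilation we assume that
\[
z_0=0,\qquad d(0)=2,\qquad D=\Om\setminus\bar B(0,1),
\]
and we put $u=0$ outside $\Om$. The function $u$ is continuous on $\bar D$. In $D$ it is real analytic, $0<u<1$, and $\nabla u\ne0$ [LNP11, Lemmas 2.2 and 4.2].

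\st{Lemma 2.1}{(a) In $D\cap\bar B(0,3/2)$ we have $u\ge c^{-1}$ and $|\nabla u|\le c$.

(b) In $D\setminus B(0,3/2)$ we have $u\,|\nabla^2u|\le c\,|\nabla u|^2$.

(c) $\int_D|\nabla u|^p\,dA\le c$.}

\pf For (a), compare $u$ with the radial solution in $1<|z|<2$, and use Theorem B.

For (b), let $|z|\ge3/2$. By Harnack's inequality and Theorem B, $|\nabla u|$ is comparable to $u(z)/d(z)$ on $B(z,d(z)/100)$. The interior H\"older estimate for $\nabla u$ then shows that the uniformly elliptic equation
\[
\Delta u+(p-2)|\nabla u|^{-2}\sum_{i,j}u_{x_i}u_{x_j}u_{x_ix_j}=0
\]
has H\"older coefficients on this disc, with scale invariant bounds. Schauder's estimate gives $|\nabla^2u(z)|\le c\,u(z)/d(z)^2$, and Theorem B gives (b).

Finally, $u$ minimizes the $p$ energy for its boundary values. Comparison with $\max(2-|z|,0)$ gives (c). $\Box$

\st{Lemma 2.2}{There is $\delta\in(0,1/2)$ such that $\hat u\le Cu$ in $\{z\in\Om:d(z)<\delta\}$. If $w\in\ar\Om$, $0<r<\delta/8$ and $\sigma>0$, then
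\[
\big(r^{p-2}\hat\mu(B(w,r))\big)^{1/(p-1)}\le C(\sigma)\Big(r^{-2}\int_{B(w,4r)}u^\sigma\,dA\Big)^{1/\sigma}.
\]}

\pf Choose $\delta$ with $\{d\le\delta\}\subset N$. On the compact set $\Om\cap\{d=\delta\}$ we have $\hat u\le Cu$, and the comparison principle gives the first claim. By [LNP11, Lemma 2.3], the left side of the display is at most $c\max_{B(w,2r)}\hat u$, hence at most $C\max_{B(w,2r)}u$. Since $u$ is a nonnegative subsolution in $B(w,8r)$, the local maximum estimate [HKM93, Chapter 3], which holds for every exponent $\sigma>0$, finishes the proof. $\Box$

\medskip
Write $u_x+iu_y=e^{v+i\theta}$, so that $v=\log|\nabla u|$ and $\theta$ is defined locally. Let $\nu=e^{i\theta}$ and $\tau=i\nu$, regarded as unit vectors. Subscripts $\nu,\tau$ denote derivatives in these directions. Let $\mathcal A$ be the symmetric matrix with
\[
\mathcal A\nu=(p-1)|\nabla u|^{p-2}\nu,\qquad\mathcal A\tau=|\nabla u|^{p-2}\tau .
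\]
The next lemma is the computation behind [BL05], kept in the form of an equality.

\st{Lemma 2.3}{In $D$ we have
\[
\theta_\nu=v_\tau,\qquad\theta_\tau=-(p-1)v_\nu,\qquad\nabla\cdot(\mathcal A\nabla v)=(p-2)\lan\mathcal A\nabla v,\nabla v\ran .
\]}

\pf The first equation expresses the symmetry of $\nabla^2u$. The second is the equation $\nabla\cdot(e^{(p-1)v}\nu)=0$, because $\nabla\cdot\nu=\theta_\tau$. Together they give
\[
\lan\mathcal A\nabla\theta,\nabla\theta\ran=|\nabla u|^{p-2}\big((p-1)v_\tau^2+(p-1)^2v_\nu^2\big)=(p-1)\lan\mathcal A\nabla v,\nabla v\ran .
\]
Differentiating (1.1) shows that $\nabla\cdot(\mathcal A\nabla e^{v+i\theta})=0$. Divide by $e^{v+i\theta}$ and take real parts to get
\[
\nabla\cdot(\mathcal A\nabla v)+\lan\mathcal A\nabla v,\nabla v\ran-\lan\mathcal A\nabla\theta,\nabla\theta\ran=0 .
\]
The third equation follows. $\Box$

\section{Proof of Theorems 1 and 2 (assuming Theorem 3).}

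\noindent{\bf Proof of Theorem 1:} The inequality follows from Theorem B and the case $\be=1$ of Theorem 3, after scaling. Near $\ar\Om$, the interior gradient estimate, Harnack's inequality, Lemma 2.2 and Theorem B give
\[
|\nabla\hat u|\le c\,\hat u/d\le C\,u/d\le C|\nabla u| .
\]
This proves the assertion about $\hat u$.

For the example we leave the normalization of section 2 and take $\Om=B(0,1)\setminus(-1,0]$, $z_0=1/2$. Put
\[
K(z)=\inf_{t>0}\,t^{-1/p}|z+t| .
\]
This function is homogeneous of degree $1-1/p$. It vanishes on the negative axis and is positive elsewhere. It is the homogeneous solution in the slit plane (compare [Ar86]), as we now check.

Off the slit, the infimum is attained at the unique positive root of $(p-1)t^2+(p-2)xt=|z|^2$. If $z+t=|z+t|e^{i\theta}$, this equation says that
\[
z=-t+pt\cos\theta\,e^{i\theta},\qquad\mbox{and then}\qquad\nabla K=t^{-1/p}e^{i\theta}.
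\]
The components of $dz$ along $\nu=e^{i\theta}$ and $\tau=i\nu$ are
\[
(p-1)\cos\theta\,dt-pt\sin\theta\,d\theta\qquad\mbox{and}\qquad\sin\theta\,dt+pt\cos\theta\,d\theta .
\]
Let $\Lambda=pt((p-1)\cos^2\theta+\sin^2\theta)$ be the determinant of this system. Inverting it gives $t_\nu=pt\cos\theta/\Lambda$ and $\theta_\tau=(p-1)\cos\theta/\Lambda$. Hence $(p-1)(\log|\nabla K|)_\nu+\theta_\tau=0$, which is the $p$ Laplace equation.

On the circle $|z|=1/8$ we have $K\le Cd$; near the slit, take $t=-x$ in the definition. On the same circle $u\ge d/C$, by radial barriers in discs tangent to the slit. So $u\ge K/C$ in $\Om\cap B(0,1/8)$. Theorem B now gives $|\nabla u|\ge|z|^{-1/p}/C$ in the right half of $B(0,1/8)$, and therefore $\nabla u\notin L^{2p}(D)$. $\Box$

\medskip
\noindent{\bf Proof of Theorem 2:} Let $r_0=\delta/8$, with $\delta$ as in Lemma 2.2. Put $Y=u/d^\ka$ in $D$ and $Y=0$ elsewhere. By Theorem 3, $|\{Y>\la\}|\le C\la^{-m}$. Thus for any set $F$ of positive area,
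\[
\int_FY^{m/2}dA\le\int_0^\infty\min(|F|,Cy^{-2})\,dy\le C|F|^{1/2}. \tag{3.1}
\]
Set
\[
\la=(t\,r^{p-2})^{1/(p-1)}r^{-\ka}=(t/r^\be)^{1/(p-1)} .
\]
Since $u\le(4r)^\ka Y$ on $B(w_j,4r)$, Lemma 2.2 with $\sigma=m/2$ gives
\[
r^2\la^{m/2}\le C\int_{B(w_j,4r)}Y^{m/2}dA .
\]
The discs $B(w_j,4r)$ have bounded overlap. Summing over $j$ and applying (3.1) to their union, we find that $nr^2\la^{m/2}\le C(nr^2)^{1/2}$. Hence $nr^2\le C\la^{-m}=C(r^\be/t)^s$. $\Box$

\medskip
\noindent{\bf Proof of Corollary 1:} From (1.3),
\[
s-1=\frac{(2-\be)(\be+p)}{\be(\be+p-2)},\qquad\be s-2=(s-1)\gamma,\qquad\mbox{where }\gamma=\frac{2\be}{\be+p}. \tag{3.2}
\]
For each $r=2^{-j}<r_0$, choose a maximal subset of $\ar\Om$ with mutual distances at least $r/2$. Let $\mathcal B_r$ be the family of discs of radius $r$ centered at its points. For each $w\in\ar\Om$ there is $B\in\mathcal B_r$ with
\[
B(w,r/2)\subset B\subset B(w,2r). \tag{3.3}
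\]

First let $1\le\be<\min(p,2)$, so that $s>1$, and let $\al<\gamma$. Sort the discs of $\mathcal B_r$ with $\hat\mu(B)\ge r^\al$ dyadically by mass. By Theorem 2 and (3.2), their total mass is at most
\[
C\sum_{i\ge0}(2^ir^\al)^{1-s}r^{\be s-2}\le Cr^{(s-1)(\gamma-\al)} .
\]
This is summable over $r=2^{-j}$. By the Borel--Cantelli lemma and (3.3), almost every $w$ satisfies $\hat\mu(B(w,r/2))<r^\al$ for all small dyadic $r$. So the lower limit in the corollary is at least $\gamma$ almost everywhere.

Next let $\be>\max(p,2)$, so that $s<1$, and let $\al>\gamma$. The discs of $\mathcal B_r$ with $\hat\mu(B)<r^\al$ have total mass at most
\[
C\sum_{i\ge0}(2^{-i}r^\al)^{1-s}r^{\be s-2}\le Cr^{(1-s)(\al-\gamma)} .
\]
As before, almost every $w$ satisfies $\hat\mu(B(w,2r))\ge r^\al$ for all small dyadic $r$. So the upper limit is at most $\gamma$ almost everywhere.

Now $\gamma$ increases with $\be$. It equals $1$ at $\be=p$ and $4/(p+2)$ at $\be=2$. Letting $\be\uparrow\min(p,2)$ in the first case and $\be\downarrow\max(p,2)$ in the second proves the first display of the corollary. The bounds for $\hd\hat\mu$ follow by the usual covering argument. $\Box$

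\medskip
\noindent{\bf Proof of Corollary 2:} Take $\be=\al+\sqrt{\al(\al+p-2)}$, so that $\al=\be^2/(2\be+p-2)$. The last expression increases for $\be\ge1$. Its values at $\be=1,2,p$ are $1/p$, $4/(p+2)$ and $p^2/(3p-2)$. Thus $\be$ is admissible, and Theorem 2 applies with
\[
s(\be-\al)=\frac{2p}{2\be+p-2}=\frac{2p}{(\sqrt\al+\sqrt{\al+p-2}\,)^2}.\qquad\Box
\]

\section{Preliminary Reductions for Theorem 3.}

Fix an admissible $\be$ and put $k=\ka-1\ge0$. Then $\be=1+(p-1)k$, and admissibility means that
\[
\ka\be-2pk=(1-k)\big(1-(p-1)k\big)=\frac{(p-\be)(2-\be)}{p-1}>0. \tag{4.1}
\]

To have a smooth boundary we work above a level curve of $u$. Let $\ep>0$ be less than half the lower bound for $u$ in Lemma 2.1 (a), and set
\[
U=u-\ep,\qquad D_\ep=\{z\in D:U(z)>0\},\qquad\Gamma=\{z\in D:U(z)=0\}.
\]
The set $\Gamma$ is a finite union of smooth closed curves. The function $U$ is smooth, with nonvanishing gradient, near the compact set $\bar D_\ep\setminus B(0,5/4)$. Constants $c$ will not depend on $\ep$. In $D_\ep$ define
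\[
Z=\ka v-k\log U,\qquad a=\frac{U\,v_\nu}{|\nabla u|},\qquad b=\frac{U\,v_\tau}{|\nabla u|},\qquad S=(p-1)a^2+b^2 .
\]
By Lemma 2.1 (a) we can fix $\ell_0=\ell_0(p,\be)\ge\ka\log(8\ka)$ so that $Z\le\ell_0$ in $D\cap\bar B(0,3/2)$. Then Lemma 2.1 (b) gives
\[
|a|+|b|\le c\qquad\mbox{on}\qquad F_0=\{z\in D_\ep:Z(z)>\ell_0\}. \tag{4.2}
\]

\subsection{Outline of the proof.}

By Theorem B, $e^Z\ge c^{-1}u/d^\ka$. So it is enough to show that $|\{Z>\ell\}|$ decays like $e^{-m\ell}$, uniformly in $\ep$. We study the map
\[
T(z)=z-\ka\,\frac{U(z)}{|\nabla u(z)|}\,\nu(z),\qquad z\in D_\ep .
\]
Its Jacobian $J$ is a linear combination of $1$, $a$ and $S$ (Lemma 4.3). Simple connectivity makes the integral of $J$ over $\{Z>\ell\}$ nonpositive (Lemma 4.4). The equation supplies two relations among the integrals of $1$, $a$ and $S$ against functions of $Z$ (Lemma 4.6). In section 5 we use these relations to express all three integrals through a single function of $\ell$, and Lemma 4.4 then forces that function to decay.

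\subsection{Several Lemmas.}

\st{Lemma 4.3}{The Jacobian of $T$ is $J=-k+\ka\big(1-(p-1)k\big)a+\ka^2S$.}

\pf Put $\rho=U/|\nabla u|$, so that $\rho_\nu=1-a$ and $\rho_\tau=-b$. By Lemma 2.3, $\rho\theta_\nu=b$ and $\rho\theta_\tau=-(p-1)a$. Since $d\nu=\tau\,d\theta$,
\[
T_\nu=(\ka a-k)\nu-\ka b\,\tau,\qquad T_\tau=\ka b\,\nu+\big(1+\ka(p-1)a\big)\tau .
\]
Thus $J=(\ka a-k)(1+\ka(p-1)a)+\ka^2b^2$, which is the stated expression. $\Box$

\st{Lemma 4.4}{For every $\ell>\ell_0$ we have $\displaystyle\int_{\{Z>\ell\}}J\,dA\le0$.}

\pf By (4.2), $J$ is bounded on $\{Z>\ell\}$. The area formula gives
\[
\int_{\{Z>\ell\}}J\,dA=\int_{\mathbb C}\ \sum_{T(z)=\xi,\ Z(z)>\ell}\mbox{sign}\,J(z)\ dA(\xi).
\]
By Sard's theorem, almost every $\xi$ is a regular value of $T$ and lies off $\Gamma$. We fix such a $\xi$ and show that the sum is nonpositive.

Consider
\[
\Phi(z)=\log U(z)-\ka\log|z-\xi|,\qquad z\in D_\ep\setminus\{\xi\}.
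\]
Let $I(y)=y/|y|^2$ be inversion in the unit circle. The definition of $T$ says that $\nabla\log U=\ka I(z-T(z))$. Hence
\[
\nabla\Phi(z)=\ka\big[I(z-T(z))-I(z-\xi)\big].
\]
So the critical points of $\Phi$ are exactly the points of $T^{-1}(\xi)$. At such a point $|z-\xi|=\ka U/|\nabla u|$, and
\[
\Phi(z)=Z(z)-\ka\log\ka,\qquad\nabla^2\Phi(z)=-\ka\,I'(z-\xi)\,T'(z),
\]
where primes denote Jacobian matrices. Inversion reverses orientation. Therefore each critical point is nondegenerate, and the index of $\nabla\Phi$ there is $-\mbox{sign}\,J(z)$. With $\la=e^\ell\ka^{-\ka}$, we must prove that
\[
\sum_{\nabla\Phi(z)=0,\ \Phi(z)>\log\la}\mbox{index}(\nabla\Phi,z)\ge0. \tag{4.5}
\]

Since $U<1$ and $\la>8^\ka$, the set
\[
G=\{z\in D:U(z)>\la|z-\xi|^\ka\}
\]
lies in $B(\xi,1/8)$. If $|\xi|<11/8$, then $G\subset B(0,3/2)$. There $Z\le\ell_0$, so the sum in (4.5) is empty.

Suppose then that $|\xi|\ge11/8$, so that $\bar B(\xi,1/8)$ misses $B(0,5/4)$. Because $\xi\notin\Gamma$, the set $\{z\in D:U(z)\ge\la|z-\xi|^\ka\}$ is a compact subset of $D_\ep$. The critical points of $\Phi$ are isolated and do not accumulate at $\xi$, so only finitely many lie in this set. Increasing $\la$ slightly does not change the sum in (4.5). We may therefore assume that $\log\la$ is a regular value of $\Phi$. Then $G$ has finitely many components, each with smooth boundary.

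We claim that every component of $G$ is simply connected. Let $\Sigma\subset G$ be a Jordan curve, and let $V$ be its interior. Since $\Om$ is simply connected, $\bar V\subset\Om$. Since also $\bar V\subset B(\xi,1/8)$, we have $\bar V\subset D$, so $U$ is $p$ harmonic near $\bar V$. On $\Sigma$ we have $U\ge\la|z-\xi|^\ka+\eta$ for some $\eta>0$. The right side is $p$ subharmonic in the plane, because the $p$ Laplacian of $|z|^\ka$ is $\ka^{p-1}\be|z|^{\be-2}\ge0$. By the comparison principle the same inequality holds in $V$. Thus $V\subset G$, and the claim follows.

Each component of $G$ is therefore bounded by one smooth Jordan curve, along which $\nabla\Phi$ is a nonzero inward normal. So $\nabla\Phi$ has winding number $1$ along this curve. If the component contains $\xi$, then $\nabla\Phi$ also has winding number $1$ on small circles about $\xi$, where the term $-\ka I(z-\xi)$ dominates. Hence the indices of the critical points in a component add up to $0$ if it contains $\xi$, and to $1$ if it does not. This proves (4.5). $\Box$

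\medskip
Let $\mathcal G$ be the space of smooth functions $g$ on $\mathbb R$ such that $g(\ell_0)=0$ and $g'$ has compact support in $(\ell_0,\infty)$. It is closed under differentiation. For $g\in\mathcal G$ and $f$ bounded on $F_0$, write
\[
[f,g]=\int_{F_0}f\,g(Z)\,dA .
\]
Define four polynomials in a variable $X$ by
\[
P=\ka X-p,\qquad Q=\ka X-2,\qquad R_1=1-kX,\qquad R_2=2-kX .
\]
Polynomials in $X$ act on $\mathcal G$ by $Xg=g'$, and these actions commute.

\st{Lemma 4.6}{For every $g\in\mathcal G$,
\[
[1,R_1g]+[a,Pg]=0,\qquad[S,Qg]+(p-1)[a,R_2g]=0 .
\]}

\pf With $\rho=U/|\nabla u|$ as in Lemma 4.3, we have $\rho Z_\nu=\ka a-k$ and $\nabla\cdot(\rho\nu)=\rho_\nu+\rho\theta_\tau=1-pa$. Hence, with $g,g'$ evaluated at $Z$,
\[
\nabla\cdot(g\,\rho\,\nu)=(g-kg')+a\,(\ka g'-pg). \tag{4.7}
\]
Next put $W=U^2|\nabla u|^{-p}$. From the definition of $\mathcal A$,
\[
W\lan\mathcal A\nabla v,\nabla v\ran=S,\qquad W\lan\mathcal A\nabla v,\nabla\log U\ran=(p-1)a .
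\]
Also
\[
\nabla(gW)=W\big[(\ka g'-pg)\nabla v+(2g-kg')\nabla\log U\big].
\]
Using the last equation of Lemma 2.3, we obtain
\[
\begin{aligned}
\nabla\cdot(g\,W\mathcal A\nabla v)&=(p-2)gS+(\ka g'-pg)S+(p-1)(2g-kg')a\\
&=S\,(\ka g'-2g)+(p-1)\,a\,(2g-kg').
\end{aligned} \tag{4.8}
\]
The two vector fields in (4.7), (4.8) are smooth in $D_\ep$ and vanish off $F_0$, in particular in $D\cap B(0,3/2)$. They are $O(U)$ near $\Gamma$, and their divergences are bounded. Apply the divergence theorem on $\{U>\eta\}$ and let $\eta\to0$. The curves $\{U=\eta\}$ have bounded length, so the boundary terms tend to zero. This gives both identities. $\Box$

\section{Proof of Theorem 3.}

\subsection{Reduction to a single function.}

By (4.1) we may define
\[
c_0=\frac{k^2}{(1-k)(1-(p-1)k)},\qquad
c_1=-\frac{\ka k}{1-k}\Big(\frac1{1-(p-1)k}+\frac12\Big),
\]
\[
c_2=\frac{\ka^2}{2(p-1)(1-k)} .
\]
We need the polynomial identities
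\[
c_0PQ-c_1R_1Q+c_2(p-1)R_1R_2=1, \tag{5.1}
\]
\[
-kPQ-\ka\big(1-(p-1)k\big)R_1Q+\ka^2(p-1)R_1R_2=2p-\ka\be X. \tag{5.2}
\]
If $k=0$ both are immediate. Let $k>0$. The coefficients of $X^2$ on the left sides are
\[
c_0\ka^2+c_1k\ka+c_2(p-1)k^2\qquad\mbox{and}\qquad k\ka^2\big[-1+(1-(p-1)k)+(p-1)k\big],
\]
and both vanish. It remains to check each identity at two points. We use $X=1/k$ and $X=2/\ka$, which are distinct because $k\neq1$.

At $X=1/k$ we have $R_1=0$ and $PQ=(1-k)(1-(p-1)k)/k^2$. So (5.1) holds there by the choice of $c_0$, and (5.2) holds by (4.1). At $X=2/\ka$ we have $Q=0$ and $R_1R_2=2(1-k)/\ka^2$. So (5.1) holds there by the choice of $c_2$, and both sides of (5.2) equal $2(p-1)(1-k)$.

Now put
\[
H=c_0+c_1a+c_2S .
\]

\st{Lemma 5.3}{For every $g\in\mathcal G$,
\[
[1,g]=[H,PQg]\qquad\mbox{and}\qquad[J,g]=\ka\be\,[H,mg-g'] .
\]}

\pf Apply Lemma 4.6 with $g$ replaced by $Pg$, $Qg$, $R_1g$ or $R_2g$. This gives
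\[
\begin{aligned}
{}[a,PQg]&=-[1,R_1Qg],& [S,PQg]&=(p-1)[1,R_1R_2g],\\
[1,R_1Qg]&=-[a,PQg],& [S,R_1Qg]&=-(p-1)[a,R_1R_2g],\\
(p-1)[1,R_1R_2g]&=[S,PQg],\quad& (p-1)[a,R_1R_2g]&=-[S,R_1Qg].
\end{aligned}
\]
For instance, $[S,PQg]=-(p-1)[a,PR_2g]=(p-1)[1,R_1R_2g]$. Expand $H$, and use each row in turn together with (5.1). We get
\[
[H,PQg]=[1,g],\qquad[H,R_1Qg]=-[a,g],\qquad(p-1)[H,R_1R_2g]=[S,g].
\]
The first of these is the first claim. Substituting all three in Lemma 4.3 and using (5.2) gives $[J,g]=[H,2pg-\ka\be g']$. Since $2p=\ka\be m$, this is the second claim. $\Box$

\subsection{The monotonicity formula.}

For $\ell\ge\ell_0$ define
\[
E(\ell)=\int_{\{Z>\ell\}}H\,dA .
\]
This function is right continuous and of bounded variation, and $|E|\le c|F_0|$ by (4.2). By Fubini's theorem,
\[
[H,g]=\int_{\ell_0}^\infty g'(\ell)E(\ell)\,d\ell\qquad\mbox{for }g\in\mathcal G. \tag{5.4}
\]

\st{Lemma 5.5}{The function $e^{m\ell}E(\ell)$ is nonincreasing and nonnegative on $[\ell_0,\infty)$.}

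\pf Let $0\le\phi\in C_0^\infty(\ell_0,\infty)$, and let $g\in\mathcal G$ satisfy $g'=\phi$. By (5.4), Lemma 5.3 and Lemma 4.4,
\[
\ka\be\int(m\phi-\phi')E\,d\ell=[J,g]=\int\phi(\ell)\int_{\{Z>\ell\}}J\,dA\,d\ell\le0 .
\]
Thus $E'+mE\le0$ in the sense of distributions. As $E$ is right continuous, $e^{m\ell}E(\ell)$ is nonincreasing.

It remains to show that $e^{m\ell}E(\ell)\to0$ as $\ell\to\infty$. Here $\ep$ is fixed, so $|\nabla u|$ is bounded above and below on $F_0$. If $k=0$, then $Z=v$ is bounded on $F_0$, and $E(\ell)=0$ for large $\ell$. If $k>0$, then $U\le C(\ep)e^{-\ell/k}$ on $\{Z>\ell\}$. Since $\nabla U\ne0$ on the smooth compact set $\Gamma$, it follows that
\[
|E(\ell)|\le c\,|\{Z>\ell\}|\le C(\ep)e^{-\ell/k}.
\]
By (4.1), $1/k>2p/(\ka\be)=m$. So the limit is zero in this case too. $\Box$

\subsection{Conclusion.}

Lemma 5.5 gives a bound whose constant does not depend on $\ep$:
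\[
0\le E(\ell)\le e^{-m(\ell-\ell_0)}E(\ell_0)\le c\,|F_0|\,e^{-m\ell},\qquad\ell\ge\ell_0. \tag{5.6}
\]
Fix a smooth function $g_0$ with $0\le g_0\le1$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Given $\ell>\ell_0$, let $g=g_0(\cdot-\ell)$. Then $(PQg)'$ is supported in $[\ell,\ell+1]$ and is bounded by $c$. Lemma 5.3, (5.4) and (5.6) yield
\[
|\{Z\ge\ell+1\}|\le[1,g]=\int(PQg)'(y)\,E(y)\,dy\le c\,|F_0|\,e^{-m\ell}. \tag{5.7}
\]
Since $U<u$ and $k\ge0$, Theorem B shows that in $D_\ep$
\[
e^Z\ge|\nabla u|^\ka u^{-k}\ge c^{-1}u/d^\ka .
\]
So there is $\la_0=\la_0(p,\be)$ such that (5.7) implies
\[
|\{z\in D_\ep:u>\la d^\ka\}|\le c\,|F_0|\,\la^{-m}\qquad\mbox{for }\la\ge\la_0 .
\]
We always have $|F_0|\le|\Om|$. If $\be=1$, then $|\nabla u|>1$ on $F_0$, so $|F_0|\le c$ by Lemma 2.1 (c). Letting $\ep\to0$ proves Theorem 3 for $\la\ge\la_0$.

For $\la<\la_0$ the bound with the factor $|\Om|$ is trivial. If $\be=1$ and $\la<\la_0$, Theorem B and Lemma 2.1 (c) give $|\{z\in D: u>\la d\}|\le c\la^{-p}\le c\la^{-2p}$. This proves Theorem 3, and with it Theorems 1 and 2 and both corollaries. $\Box$

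\begin{thebibliography}{Mak98}

\bibitem[ALV15]{ALV} M. Akman, J. Lewis and A. Vogel, {\em Hausdorff dimension and $\sigma$ finiteness of $p$ harmonic measures in space when $p\ge n$}, Nonlinear Anal. 129 (2015); arXiv:1306.5617.

\bibitem[Ar86]{Ar} G. Aronsson, {\em Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$}, Manuscripta Math. 56 (1986).

\bibitem[BJ26]{BJ} M. Badger and R. Jain, {\em Universal dimension drop for harmonic measure}, arXiv:2612.15393.

\bibitem[BL05]{BL} B. Bennewitz and J. Lewis, {\em On the dimension of $p$-harmonic measure}, Ann. Acad. Sci. Fenn. Math. 30 (2005), 459--505.

\bibitem[Br78]{Br} J. Brennan, {\em The integrability of the derivative in conformal mapping}, J. London Math. Soc. (2) 18 (1978).

\bibitem[CJ92]{CJ} L. Carleson and P. Jones, {\em On coefficient problems for univalent functions and conformal dimension}, Duke Math. J. 66 (1992).

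\bibitem[CM94]{CM} L. Carleson and N. Makarov, {\em Some results connected with Brennan's conjecture}, Ark. Mat. 32 (1994).

\bibitem[HKM93]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, {\em Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem[HS05]{HS} H. Hedenmalm and S. Shimorin, {\em Weighted Bergman spaces and the integral means spectrum of conformal mappings}, Duke Math. J. 127 (2005).

\bibitem[KK94]{KK} T. Kilpel\"ainen and P. Koskela, {\em Global integrability of the gradients of solutions to partial differential equations}, Nonlinear Anal. 23 (1994).

\bibitem[Kr96]{Kr} P. Kraetzer, {\em Experimental bounds for the universal integral means spectrum of conformal maps}, Complex Variables Theory Appl. 31 (1996).

\bibitem[L12]{L12} J. Lewis, {\em Applications of boundary Harnack inequalities for $p$ harmonic functions and related topics}, in Lecture Notes in Math. 2045, Springer, 2012.

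\bibitem[L15]{L15} J. Lewis, {\em $p$ harmonic measure in simply connected domains revisited}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[LNP11]{LNP} J. Lewis, K. Nystr\"om and P. Poggi-Corradini, {\em $p$ harmonic measure in simply connected domains}, Ann. Inst. Fourier 61 (2011), 689--715; arXiv:0902.0013.

\bibitem[Mak85]{M85} N. Makarov, {\em On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. (3) 51 (1985).

\bibitem[Mak98]{M98} N. Makarov, {\em Fine structure of harmonic measure}, Algebra i Analiz 10 (1998).

\bibitem[O26]{O} OpenAI, {\em Brennan's conjecture and sharp inverse-square integral means}, preprint, 2026 (cited from memory).

\end{thebibliography}

\end{document}
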